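# Tree Flow Sparsifiers of Optimal Quality via Weighted Expander Decomposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weighted undirected graph on $n$ vertices has a *single* decomposition tree that predicts the congestion of every multicommodity demand up to a factor $O(\log n)$. This is optimal, and it improves the bound $O(\log^2 n\log\log n)$ of Harrelson, Hildrum and Rao from 2003. Each level of the tree is a weighted expander decomposition with vertex demands. We also obtain weak flow-expander decompositions with optimal overhead $O(\log n)$. Both results are existential.

## 1 Introduction

A *tree flow sparsifier of quality $q$* for a graph $G$ is a laminar family of vertex sets such that every multicommodity demand that fits through the cuts of these sets can be routed in $G$ with congestion $q$. It is the hierarchical form of expander decomposition, and a basic tool in oblivious routing, graph partitioning and maximum flow algorithms.

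Räcke [Räc02] proved that quality $O(\log^3 n)$ is always achievable, and Harrelson, Hildrum and Rao [HHR03] obtained $O(\log^2 n\log\log n)$ in polynomial time. To our knowledge this is still the best published bound, even existentially. Near-linear-time constructions have larger quality [RST14, ADK26]. Grids require quality $\Omega(\log n)$ [BL97, MMVW97]. The gap has been closed or narrowed for two relaxations. Räcke [Räc08] obtained $O(\log n)$ with a *convex combination* of trees. Räcke and Shah [RS14] showed that a single tree can preserve *cuts* within $O(\log n\log\log n)$, which for flows again gives $O(\log^2 n\log\log n)$.

A gap is present even for one level of the hierarchy. Li and Saranurak [LS21] gave a deterministic almost-linear-time expander decomposition for weighted graphs with vertex demands, where expansion is measured by cuts. For flow expansion, the classical overhead $O(\log^2 n)$ was recently reduced to $\log^{1+o(1)}n$ by Bansal, Jambulapati and Saranurak [BJS26], and to $O(\log n\log\log n)$ by Anand [Ana26].

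In this paper, we show that a single tree of quality $O(\log n)$ always exists, for arbitrary positive weights. As a corollary, we obtain overhead $O(\log n)$ for flow-expander decomposition with weights and demands, in the *weak* sense of [ST04, LRW25], where flow paths may leave their cluster. The proof uses a fixed-point theorem and exact minimization over partitions, so it does not give a polynomial-time algorithm. We also leave open the optimal overhead when paths must stay inside their cluster.

### 1.1 Preliminaries

Throughout, $G=(V,E)$ is a simple connected undirected graph with $n\ge2$ vertices and weights $c_e>0$. A *mass* on $H\subseteq V$ is a function $\mu:H\to\mathbb R_{\ge0}$. Masses play the role of the vertex demands of [LS21]. Inequalities between masses or distributions are pointwise.

For $X\subseteq H$, let $\delta_H(X)$ be the weight of the edges between $X$ and $H\setminus X$, and let $\delta=\delta_V$. For a partition $\mathcal P$ of $H$, let $\mathcal P(v)$ be the part containing $v$, and let $\mathrm{cut}(\mathcal P)$ be the weight of the edges between parts. The mass $\partial\mathcal P$ assigns to $v$ the weight of its edges to $H\setminus\mathcal P(v)$. The cut edges with an endpoint in $X$ weigh at least $\partial\mathcal P(X)/2$.

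Our metrics may vanish on distinct points. The letter $d$ denotes an arbitrary metric on $V$. **Unless we explicitly fix $d$, an inequality involving $d$ holds for all metrics, and the other objects in it do not depend on $d$.** For distributions $p,p'$ on $V$, let $d(p,p')=\sum_{u,v}p(u)p'(v)d(u,v)$, and identify a vertex with its point distribution. The triangle inequality continues to hold. We write

$$\langle\mu,p\rangle_X=\sum_{x\in X}\mu(x)\,d(x,p),\qquad W_H=\sum_{uv\in E(G[H])}c_{uv}\,d(u,v).$$

For $h:H\to\mathbb R_{\ge0}$, the quantities $\delta^h_H(X)$ and $W_H^h$ are defined like $\delta_H(X)$ and $W_H$, with $c_{uv}$ replaced by $(h(u)+h(v))c_{uv}$.

A *demand* $D$ assigns a nonnegative value to each pair of vertices. The following is linear programming duality.

**Fact 1.1** ([Iri71, OK71]). *A demand $D$ can be routed with congestion $q$ if and only if $\sum_{\{u,v\}}D(u,v)d(u,v)\le qW_V$ for every metric $d$.*

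**Lemma 1.2.** *If masses $a,b$ satisfy $a(X)\le b(X)+\delta_H^h(X)$ for all $X\subseteq H$, then $\langle a,p\rangle_H\le\langle b,p\rangle_H+W^h_H$ for every distribution $p$.*

*Proof.* Take $X=\{x\in H:d(x,p)>t\}$ and integrate over $t\ge0$. An edge $uv$ is cut for a set of $t$ of measure at most $d(u,v)$. ∎

For a metric $\rho$ on $H$ with closed balls $B(v,r)$, define

$$\alpha_\rho(v)=1+\int_0^1\ln\frac{|H|}{|B(v,r)|}\,dr .$$

We use the random partitions of [CKR01], analyzed as in [FRT04, MN07].

**Lemma 1.3.** *For $0<\Delta\le1$, there is a random partition of $H$ into sets of $\rho$-diameter at most $\Delta$ that separates $u$ and $v$ with probability at most $64\rho(u,v)\alpha_\rho(u)/\Delta^2$.*

*Proof.* Choose $r\in[\Delta/4,\Delta/2]$ and an order on $H$ uniformly at random. Assign each vertex to the first vertex within distance $r$ of it. We may assume $t=\rho(u,v)\le\Delta/8$, since otherwise the bound exceeds $1$.

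If the first vertex of $B(u,r+t)$ lies in $B(u,r-t)$, then $u$ and $v$ are not separated. So, given $r$, they are separated with probability at most $\ln(|B(u,r+t)|/|B(u,r-t)|)$. The average over $r$ is at most $\frac{8t}{\Delta}\ln\frac{|H|}{|B(u,\Delta/8)|}$, and this logarithm is at most $8\alpha_\rho(u)/\Delta$. ∎

We also use the minimax theorem and Kakutani's theorem [Kak41]. The latter states that a set-valued map from a nonempty compact convex subset of $\mathbb R^N$ to itself has a fixed point if it has a closed graph and nonempty convex values.

## 2 Labeled Decompositions and Tree Flow Sparsifiers

We begin with the formal definition and the main result.

**Definition 2.1** (Tree flow sparsifier). Let $\mathcal T$ be a laminar family containing $V$ and all singletons. A demand is *$\mathcal T$-feasible* if, for each $S\in\mathcal T$, the total demand between $S$ and $V\setminus S$ is at most $\delta(S)$. We call $\mathcal T$ a *tree flow sparsifier of quality $q$* if every $\mathcal T$-feasible demand can be routed in $G$ with congestion $q$.

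Every demand routable in $G$ with congestion $1$ is $\mathcal T$-feasible. Hence the tree of $\mathcal T$, with capacity $\delta(S)$ on the edge above $S$, approximates the optimal congestion of every demand within a factor $q$.

**Theorem 2.2.** *Every graph has a tree flow sparsifier of quality $O(\log n)$. Moreover, the routing can be chosen to be oblivious: each pair of vertices uses a fixed unit flow.*

**Corollary 2.3** (Weak flow-expander decomposition). *For every mass $\mu$ on $V$ and every $\epsilon>0$, there is a partition $V_1,\dots,V_k$ of $V$ such that:*

1. *$\sum_i\delta(V_i)\le\epsilon\mu(V)$, and*
2. *every demand $D$ that is supported on pairs within parts and satisfies $\sum_vD(u,v)\le\mu(u)$ for all $u$ can be routed in $G$ with congestion $O(\epsilon^{-1}\log n)$.*

As in [Räc02], every cluster of the tree receives a *label*, which is a distribution on $V$ through which its traffic is routed. Our labels need not be supported in their clusters. The main technical result constructs one level of the tree. Fix $\eta=10^{-5}$. The constants hidden in $O(\cdot)$ depend only on $\eta$.

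**Theorem 2.4** (Labeled decomposition). *Let $H\subseteq V$, let $\mu$ be a strictly positive mass on $H$, and let $y$ be a distribution on $V$. Let $\mathcal F$ be a family of subsets of $H$ that is closed under taking subsets. Suppose that some random partition $\mathcal P$ of $H$ into members of $\mathcal F$ has $\mathbb E\,\partial\mathcal P\le\eta\mu$.*

*Then there are a metric $\rho$ on $H$, a partition $\mathcal C$ of $H$ with labels $\pi_C$, and a mass $\mu'\ge\mu+\partial\mathcal C$ such that the following hold for $h(v)=\alpha_\rho(v)+\ln(|H|/|\mathcal C(v)|)$.*

1. *Every part of $\mathcal C$ belongs to $\mathcal F$ and has $\rho$-diameter at most $1$.*
2. *For each integer $j\ge0$, some random partition $\mathcal P$ of $H$ into sets of $\rho$-diameter at most $2^{-j}$ has $\mathbb E\,\partial\mathcal P\le\eta4^j(\mu'-\mu)$.*
3. *$\mu'(X)\le6\mu(X)+O(\delta_H^h(X))$ for all $X\subseteq H$.*
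4. *$\sum_{C\in\mathcal C}\langle\mu',\pi_C\rangle_C\le144\eta\,\langle\mu,y\rangle_H+O(W_H^h)$.*

Here $y$ will be the label of $H$. Item 4 says that the new mass can be routed to the new labels by reusing the old routing at a small rate, with additional congestion $O(h)$. Item 2 allows later levels to cut at smaller and smaller $\rho$-radii. This makes $h-1$ telescope along the tree, in the spirit of [Sey95, FRT04].

We prove Theorem 2.4 in Sections 2.1–2.3, with $H,\mu,y,\mathcal F$ fixed, and deduce the other two results in Section 2.4.

### 2.1 Equilibrium Lengths

We first find a *random* partition that can be routed on average. As in [Räc08], edge lengths act as prices. In our case the congestion allowed on an edge depends on the lengths themselves, so we choose them by a fixed-point argument.

A *kernel* $K$ on a set $R$ assigns a distribution $K(x)$ on $V$ to each $x\in R$. Given a metric $\rho$ on $H$, let $K_1(x)$ be the uniform distribution on $B(x,r)$, averaged over $r\in[1,2]$. Define $K_2(x)$ in the same way with $r\in[4,5]$. For a partition $\mathcal P$, let $z_{\mathcal P}(x)$ be the first vertex of $\mathcal P(x)$ in some fixed order.

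**Definition 2.5.** Given a metric $\rho$ and a mass $m$ on $H$, a partition $\mathcal P$ of $H$ is *admissible* if its parts belong to $\mathcal F$ and have $\rho$-diameter at most $1$, and

$$\partial\mathcal P(X)\le2\delta_H(X)+\eta\,m(X)\qquad\text{for all }X\subseteq H.\tag{1}$$

**Lemma 2.6.** *There are a metric $\rho$ on $H$, a mass $m\ge\mu$, and a distribution $\mathcal D$ over admissible partitions such that, with $\alpha=\alpha_\rho$:*

- *(a) item 2 of Theorem 2.4 holds with $m$ in place of $\mu'$;*
- *(b) $m(X)\le2\mu(X)+O(\delta^\alpha_H(X))$ for all $X\subseteq H$;*
- *(c) $\sum_{x\in H}m(x)\big[d(x,K_1(x))+d(x,K_2(x))+\mathbb E_{\mathcal P\sim\mathcal D}\,d(x,z_{\mathcal P}(x))\big]\le O(W_H^\alpha)$.*

*Proof.* For lengths $\ell\in[0,6]^{E(G[H])}$, let $\rho$ be the shortest-path distance in $G[H]$, truncated at $6$. Put

$$\lambda_{uv}=\frac{3840}{\eta}\big(\alpha_\rho(u)+\alpha_\rho(v)\big),\qquad m(v)=\mu(v)+\frac1{60}\sum_{e\in E(G[H]),\ e\ni v}c_e\lambda_e\ell_e .$$

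The quantities $\rho,\lambda,m,K_1,K_2$ are continuous in $\ell$. Indeed, for all but finitely many radii, each ball is unchanged by a small perturbation of $\ell$, so dominated convergence applies. Since $\rho(u,v)\le\ell_{uv}$ on edges, Lemma 1.3 gives (a) for every $\ell$.

**Admissible partitions exist for every $\ell$.** Take the common refinement of the random partition in the hypothesis of Theorem 2.4 and the one from (a) with $j=0$. Its parts belong to $\mathcal F$ and have diameter at most $1$, and its expected boundary mass is at most $\eta m$.

Among all partitions whose parts belong to $\mathcal F$ and have diameter at most $1$, let $\mathcal P$ minimize $\mathrm{cut}(\mathcal P)$. Given $X$, some outcome $\mathcal P'$ of the refinement has $\partial\mathcal P'(X)\le\eta m(X)$. Use $\mathcal P'$ on $X$ and $\mathcal P$ on $H\setminus X$. This increases the cut by at most $\delta_H(X)+\eta m(X)/2-\partial\mathcal P(X)/2$. Minimality gives (1).

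**The fixed point.** Consider flows of the following form. Choose a distribution $\mathcal D$ over admissible partitions. Every $x$ sends $m(x)$ units to each of three distributions: $K_1(x)$, $K_2(x)$, and the law of $z_{\mathcal P}(x)$. It uses only simple paths in $G[H]$ of $\ell$-length at most $5$. Let $\mathcal L(\ell)$ be the set of edge-load vectors of these flows.

The sets $\mathcal L(\ell)$ are nonempty, convex and uniformly bounded. The map $\mathcal L$ has a closed graph, because there are finitely many partitions and simple paths, and both admissibility and having length at most $5$ are closed conditions on $\ell$. Apply Kakutani's theorem, on a sufficiently large box, to

$$(\ell,f)\ \longmapsto\ \Big(\arg\max_{\ell'\in[0,6]^{E(G[H])}}\ \sum_e\ell'_e\big(f_e-c_e\lambda_e(\ell)\big)\Big)\times\mathcal L(\ell).$$

Let $(\ell,f)$ be a fixed point. If $f_e>c_e\lambda_e$, then $\ell_e=6$, so no path uses $e$, a contradiction. Thus $f_e\le c_e\lambda_e$ for all $e$, which gives (c). If $f_e<c_e\lambda_e$, then $\ell_e=0$. Thus $c_e\lambda_e\ell_e=f_e\ell_e$ for all $e$.

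Finally, fix $X$. A path that meets $X$ either starts in $X$ or uses an edge between $X$ and $H\setminus X$, and it has length at most $5$. Therefore

$$60\big(m(X)-\mu(X)\big)\le2\sum_{e\text{ meeting }X}f_e\ell_e\le10\Big(3m(X)+\frac{3840}{\eta}\delta_H^\alpha(X)\Big),$$

which rearranges to (b). ∎

Fix the objects of Lemma 2.6 and any one admissible partition $\mathcal A$. For a kernel $K$ on $R$ and $X\subseteq R$, let

$$\mathrm{cost}_X(K)=\sum_{x\in X}m(x)\,d(x,K(x)),\qquad \bar K=\frac1{m(R)}\sum_{x\in R}m(x)K(x).$$

We call $K$ *$k$-flat* if $K(x)\le k\bar K$ for all $x\in R$. A $1$-flat kernel is constant, so it is just a label for $R$.

**Lemma 2.7.** *Every $P\in\mathcal A$ has a $(|H|/|P|)^2$-flat kernel $K_P$ with $\mathrm{cost}_P(K_P)\le\mathrm{cost}_P(K_1)+\mathrm{cost}_P(K_2)$.*

*Proof.* Let $t=|P|/|H|$, fix $x_0\in P$, and let $\nu$ be uniform on $B_0=B(x_0,3)$. For $x\in P$ we have $P\subseteq B(x,1)$ and $B(x,2)\subseteq B_0\subseteq B(x,4)$. Hence $K_1(x)\le\nu/t$ and $K_2(x)\ge t\nu$.

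Put $K_P(x)=(1-t)K_1(x)+t\nu$. Then $K_P(x)\le K_1(x)+K_2(x)$, which bounds the cost. Also $t\nu\le K_P(x)\le\nu/t$, which gives flatness. ∎

### 2.2 Rounding to a Single Partition

A single sample from $\mathcal D$ is not enough, since only the average of its demand is known to be routable. Instead, we let many sets of tiny mass draw *independent* samples. Each vertex first spreads its traffic by a flat kernel, as with the random intermediate destinations of [VB81]. A tiny set then has little influence on the traffic between any two vertices, so the total traffic stays close to its mean.

There may be no cheap way to cut a region into tiny sets. In that case its subsets expand, and we use this to improve the flatness from $k$ to $\sqrt k$. The losses in successive rounds form a geometric series. The following procedure, run on every $P\in\mathcal A$, combines the two cases.

> **Round**$(P)$
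>
> 1. Let $J\ge0$ be the least integer with $2^{2^J}\ge(|H|/|P|)^2$. For $0\le j\le J$, set
> $$k_j=2^{2^{J-j}},\quad \eta_j=(3/4)^j\eta,\quad\tau_j=\eta^2k_j^{-8},\quad L_j=\ln(k_j/\tau_j),\quad\gamma_j=\eta_j/L_j .$$
> Declare $P$ a *region* of depth $0$, with the kernel $K_P$ of Lemma 2.7.
> 2. For $j=0,\dots,J$, and for each region $R$ of depth $j$ with its $k_j$-flat kernel $K_R$:
>    - (a) Choose a partition $\mathcal R$ of $R$ that minimizes
>    $$\mathrm{cut}(\mathcal R)-\gamma_j\sum_{S\in\mathcal R}m(S)\min\Big\{\ln\frac{m(R)}{m(S)},\,L_j\Big\}.$$
>    - (b) Call $S\in\mathcal R$ *tiny* if $m(S)\le\tau_jm(R)$. Split and label the tiny parts by Lemma 2.10, and output the resulting sets.
>    - (c) For every other $S\in\mathcal R$, obtain a kernel $K_S$ from $K_R$ by Lemma 2.9. If $j<J$, declare $S$ a region of depth $j+1$. If $j=J$, then $K_S$ is constant; output $S$ with this label.

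Let $g(v)=\alpha(v)+\ln(|H|/|\mathcal A(v)|)$. The guarantee of the procedure is as follows.

**Lemma 2.8.** *The output sets form a partition $\mathcal B$ that refines $\mathcal A$, with labels $\pi_B$, such that*

$$\partial\mathcal B(X)\le28\eta\,m(X)+O(\delta^g_H(X))\qquad\text{for all }X\subseteq H,\tag{2}$$

$$\sum_{B\in\mathcal B}\langle m,\pi_B\rangle_B\le8\eta\,\langle m,y\rangle_H+O(W_H^g).\tag{3}$$

We first prove the two lemmas that the procedure calls. The first uses exponential clocks, as in [BNS13, MPX13]. It is important that the old cost appears in it with coefficient exactly $1$.

**Lemma 2.9.** *Let $k\ge2$ and $\gamma>0$. Let $K$ be a kernel on $S$ with $K(x)\le k\nu$ for some distribution $\nu$ and all $x\in S$. Suppose that*

$$\delta_S(X)\ge\gamma\,m(X)\min\Big\{\ln\frac{m(S)}{m(X)},\ \ln k\Big\}\qquad\text{for all nonempty }X\subseteq S.\tag{4}$$

*Then there is a $\sqrt k$-flat kernel $K'$ on $S$ with $\mathrm{cost}_S(K')\le\mathrm{cost}_S(K)+O(W_S/\gamma)$. If $k=2$, then $K'$ can be taken $1$-flat.*

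*Proof.* The kernels of a given flatness form a polytope, and so do the metrics whose distances sum to $1$. The required inequality is affine in $K'$ and linear in $d$. By the minimax theorem, it suffices to find $K'$ for each fixed $d$.

Fix $d$, and write $M=m(S)$ and $W=W_S$. By (4), $G[S]$ is connected. So if $W=0$, then $d$ vanishes on $S$, and we send all of $S$ to one of its vertices. Otherwise, set

$$b=\frac{\gamma M\ln k}{96W},\qquad F(x)=-\frac1b\ln\sum_v\nu(v)e^{-b\,d(x,v)} .$$

The function $F$ is $1$-Lipschitz. From $\nu\ge K(x)/k$ and Jensen's inequality,

$$F(x)\le d(x,K(x))+\frac{\ln k}{b}.\tag{5}$$

For $v$ in the support of $\nu$, draw independent exponential variables $\xi_v$ of rate $\nu(v)$. Let $\sigma(x)$ be the $v$ that minimizes $\xi_ve^{b\,d(x,v)}$. We call the nonempty sets $\sigma^{-1}(v)\subseteq S$ *cells*. Then

$$\Pr[\sigma(x)=v]=\nu(v)\,e^{-b(d(x,v)-F(x))}.$$

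So the *excess* $\big(d(x,\sigma(x))-F(x)\big)_+$ exceeds $s$ with probability at most $e^{-bs}$, and its expectation is at most $1/b$.

In a race of independent exponentials with rates $r_v$, the winner beats all the others by a factor $\theta\ge1$ with probability $\sum_vr_v/(r_v+\theta\sum_{u\ne v}r_u)\ge1/\theta$. Taking $\theta=e^{2b\,d(x,x')}$ shows that $\Pr[\sigma(x)\ne\sigma(x')]\le2b\,d(x,x')$. By Markov's inequality, we can fix an outcome in which the edges between cells weigh at most $6bW$ and the $m$-weighted total excess is at most $3M/b$.

Call a cell *large* if its mass exceeds $M/\sqrt k$. By (4), every other cell $X$ has $\delta_S(X)\ge\frac12\gamma m(X)\ln k$. These other cells therefore have total mass at most $24bW/(\gamma\ln k)=M/4$. Let $Z$ be the set of values of $\sigma$ on large cells. Let $K'(x)=\sigma(x)$ for $x$ in a large cell, and otherwise let $K'(x)$ be a point of $Z$ nearest to $x$. Each point of $Z$ receives mass more than $M/\sqrt k$, so $K'$ is $\sqrt k$-flat. If $k=2$, then $|Z|=1$ and $K'$ is $1$-flat.

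It remains to bound the cost. The function $\phi(x)=\min_{z\in Z}d(x,z)-F(x)$ is $2$-Lipschitz, and on large cells it is at most the excess. Thus, for $s\ge12/b$, the set $X_s=\{x\in S:\phi(x)>s\}$ has mass at most $M/4+M/4$. By (4),

$$\sum_{x\in S}m(x)\big(\phi(x)-12/b\big)_+=\int_{12/b}^\infty m(X_s)\,ds\le\frac1{\gamma\ln2}\int_{12/b}^\infty\delta_S(X_s)\,ds\le\frac{2W}{\gamma\ln2}.$$

Together with (5), this gives

$$\mathrm{cost}_S(K')\le\mathrm{cost}_S(K)+\frac{(\ln k+3+12)M}{b}+\frac{2W}{\gamma\ln2}=\mathrm{cost}_S(K)+O(W/\gamma).\qquad∎$$

**Lemma 2.10.** *Let $K$ be a $k$-flat kernel on $R$, where $k\ge2$, and let $\tau=\eta^2k^{-8}$. Let $U\subseteq R$ be a disjoint union of sets $Q$ with $m(Q)\le\tau m(R)$. Then we can choose an admissible partition $\mathcal P_Q$ for each $Q$, and a label $\pi_B$ for each nonempty intersection $B$ of $Q$ with a part of $\mathcal P_Q$, so that*

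$$\sum_B\langle m,\pi_B\rangle_B\le10\,\mathrm{cost}_U(K)+8\sum_{x\in U}m(x)\,\mathbb E_{\mathcal P\sim\mathcal D}\,d(x,z_{\mathcal P}(x))+\frac{8\eta}k\big(\mathrm{cost}_R(K)+\langle m,y\rangle_R\big).$$

*Proof.* Let $\nu=\bar K$. All sums over $u,v$ below range over ordered pairs in the support of $\nu$. Sample the partitions $\mathcal P_Q\sim\mathcal D$ independently. Let $p_B$ be the $m$-weighted average of $K(x)$ over $x\in B$, and put

$$A(u,v)=\sum_Bm(B)\,p_B(u)\,p_B(v).$$

All $x\in B\subseteq Q$ have the same center $z=z_{\mathcal P_Q}(x)$, and $d(p_B,p_B)\le2d(p_B,z)$. Hence

$$\sum_{u,v}\mathbb E A(u,v)\,d(u,v)\le2\,\mathrm{cost}_U(K)+2\sum_{x\in U}m(x)\,\mathbb E\,d(x,z_{\mathcal P}(x)).\tag{6}$$

Since $p_B\le k\nu$, each $Q$ contributes to $A(u,v)/(m(R)\nu(u)\nu(v))$ an independent term in $[0,k^2m(Q)/m(R)]$. So the symmetric random function

$$\Delta(u,v)=\frac{A(u,v)-\mathbb EA(u,v)}{m(R)\,\nu(u)\nu(v)}$$

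satisfies $\mathbb E\Delta(u,v)^2\le k^4\tau$. Fix an outcome with $\sum_{u,v}\nu(u)\nu(v)\Delta(u,v)^2\le k^4\tau$. This choice does not involve $d$.

Call $u$ *good* if $\sum_v\nu(v)|\Delta(u,v)|\le\eta/k$. By the Cauchy–Schwarz and Markov inequalities, the other vertices have $\nu$-measure at most $k^6\tau/\eta^2\le1/(2k)$. Thus every $K(x)$ puts probability at least $1/2$ on good vertices.

Let $K'(x)\le2K(x)$ be $K(x)$ conditioned on being good. Let $\pi_B$ be the $m$-weighted average of $K'(x)$ over $B$. Then $\pi_B\le2p_B$, and $\pi_B$ is supported on good vertices. By the triangle inequality,

$$\sum_B\langle m,\pi_B\rangle_B\le\mathrm{cost}_U(K')+\sum_Bm(B)\,d(\pi_B,\pi_B)\le2\,\mathrm{cost}_U(K)+4\sum_{u,v\text{ good}}A(u,v)\,d(u,v).$$

Use $A\le\mathbb EA+|A-\mathbb EA|$. The first term is bounded by (6). For the second term, we use $d(u,v)\le d(u,y)+d(v,y)$ and the definition of good vertices:

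$$\sum_{u,v\text{ good}}|A(u,v)-\mathbb EA(u,v)|\,d(u,v)\le\frac{2\eta}k\,m(R)\,d(\nu,y)\le\frac{2\eta}k\big(\mathrm{cost}_R(K)+\langle m,y\rangle_R\big).\qquad∎$$

We can now analyze the procedure.

*Proof of Lemma 2.8.* Fix $P\in\mathcal A$, and let $T=1+\ln(|H|/|P|)$. Then $T\le g$ on $P$. We have $2^J=O(T)$ and $L_j=O(2^{J-j})$, so

$$\sum_j1/\gamma_j=O(T),\qquad\sum_j\eta_j\le4\eta,\qquad\sum_j1/k_j\le1.\tag{7}$$

**The procedure is well defined.** View the objective in Step 2(a) as giving each vertex a reward per unit of mass. This reward lies in $[0,\eta_j]$ and does not decrease when the vertex's part shrinks.

If $S$ is not tiny, then $\ln(m(R)/m(S))<L_j-\ln k_j$. Splitting a nonempty proper subset $X$ off $S$ adds $\delta_S(X)$ to the cut. It adds at least $\gamma_jm(X)\min\{\ln(m(S)/m(X)),\ln k_j\}$ to the total reward. By minimality, (4) holds with $k=k_j$ and $\gamma=\gamma_j$. So Lemma 2.9 applies with $\nu=\bar K_R$. For $j<J$ it returns a $k_{j+1}$-flat kernel. For $j=J$ it returns a constant kernel, since $k_J=2$.

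**The boundary.** Given $X\subseteq R$, modify $\mathcal R$ by removing $X$ from all parts and making it a new part. The cut increases by at most $\delta_R(X)-\partial\mathcal R(X)/2$, and the total reward decreases by at most $\eta_jm(X)$. Hence

$$\partial\mathcal R(X)\le2\delta_R(X)+2\eta_jm(X).$$

Let $\mathcal Q$ be the partition of $H$ into all the tiny parts and all the sets output in Step 2(c). Regions of the same depth are disjoint, and there are $J+1=O(T)$ depths within $P$. Sum the last inequality over all regions, and add (1) for $\mathcal A$. This gives, for all $X\subseteq H$,

$$\partial\mathcal Q(X)\le9\eta\,m(X)+O(\delta_H^g(X)).$$

Inside a tiny part $Q$, the partition $\mathcal P_Q$ adds at most $2\delta_H(X\cap Q)+\eta m(X\cap Q)$ to the boundary mass of $X$, by (1). Also $\sum_Q\delta_H(X\cap Q)\le\delta_H(X)+\partial\mathcal Q(X)$. Therefore

$$\partial\mathcal B(X)\le3\,\partial\mathcal Q(X)+2\delta_H(X)+\eta m(X),$$

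which proves (2).

**The cost.** Within $P$, let $\Gamma_j$ be the total cost of the kernels of the regions of depth $j$. Let $\Gamma'_j$ be the portion of $\Gamma_j$ that comes from vertices in tiny parts of these regions. Let $\Gamma_{J+1}$ be the total cost of the constant kernels in Step 2(c). Lemma 2.9 gives

$$\Gamma_{j+1}+\Gamma_j'\le\Gamma_j+O(W_P/\gamma_j).$$

By (7), every $\Gamma_j$, and also $\Gamma_{J+1}+\sum_j\Gamma'_j$, is at most $\Gamma_0+O(TW_P)$. Now sum Lemma 2.10 over all regions in $P$. Each vertex lies in at most one tiny part, and $\sum_j1/k_j\le1$. We get

$$\sum_{B\subseteq P}\langle m,\pi_B\rangle_B\le O(\Gamma_0+TW_P)+8\sum_{x\in P}m(x)\,\mathbb E\,d(x,z_{\mathcal P}(x))+8\eta\langle m,y\rangle_P .$$

Summing over $P\in\mathcal A$, and applying Lemmas 2.7 and 2.6(c), proves (3). ∎

### 2.3 Completing the Proof of Theorem 2.4

The boundary mass of each part must also reach the label of that part. We arrange this by trimming each part along a minimum cut, a standard device [RST14, SW19]. The trimmed vertices keep the old label $y$.

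*Proof of Theorem 2.4.* Write $\partial=\partial\mathcal B$, and let $c(X,X')$ be the weight of the edges between $X$ and $X'$. For each $B\in\mathcal B$, choose $Y\subseteq B$ to maximize $\partial(Y)-m(Y)-\delta_B(Y)$, and put $B'=B\setminus Y$. Give $B'$ the label $\pi_B$ and $Y$ the label $y$. Let $\mathcal C$ consist of all the nonempty sets $B'$ and $Y$, and put $\mu'=m+\partial\mathcal C$.

Since $\mathcal C$ refines $\mathcal A$, item 1 holds and $g\le h$. Item 2 follows from Lemma 2.6(a), because $\mu'\ge m$.

Comparing $Y$ with $Y\cup X$ and with $Y\setminus X$, respectively, gives

$$\partial(X)+c(X,Y)\le m(X)+\delta_{B'}(X)\qquad(X\subseteq B'),$$
$$m(X)+c(X,B')\le\partial(X)+\delta_Y(X)\qquad(X\subseteq Y).$$

Consequently,

$$\mu'(X)\le2m(X)+\delta_{B'}(X)\quad(X\subseteq B'),\qquad\mu'(X)\le2\partial(X)+\delta_Y(X)\quad(X\subseteq Y).\tag{8}$$

For any $X\subseteq H$, summing (8) over the parts gives $\mu'(X)\le2m(X)+2\partial(X)+\delta_H(X)$. By (2), this is at most $3m(X)+O(\delta^h_H(X))$. Lemma 2.6(b) now gives item 3.

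For item 4, apply Lemma 1.2 inside each part, using (8):

$$\sum_{C\in\mathcal C}\langle\mu',\pi_C\rangle_C\le2\sum_{B\in\mathcal B}\langle m,\pi_B\rangle_B+2\langle\partial,y\rangle_H+W_H .$$

By (3), and by (2) with Lemma 1.2, the right side is at most $(16+56)\eta\langle m,y\rangle_H+O(W^h_H)$. Finally, Lemmas 2.6(b) and 1.2 give $\langle m,y\rangle_H\le2\langle\mu,y\rangle_H+O(W_H^h)$. ∎

### 2.4 Completing the Proofs of Theorem 2.2 and Corollary 2.3

We apply Theorem 2.4 level by level. The mass grows geometrically, and this pays for cutting each earlier metric at half of the previous radius.

*Proof of Theorem 2.2.* Let $\theta_i=48^i\min_ec_e/n$. Let $G_i$ be the spanning subgraph of $G$ whose edges have $c_e\ge\eta\theta_i/n$. We build successively finer labeled partitions $\mathcal H_i$ of $V$, together with masses $\mu_i$. Start with $\mathcal H_0=\{V\}$, an arbitrary vertex as its label, and $\mu_0\equiv\theta_0$.

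At level $i$, apply Theorem 2.4 to each $H\in\mathcal H_i$, with the mass $\mu_i$ and with $y$ equal to the label of $H$. Denote the outputs by $\rho_i$, $\mu_i'$ and $h_i$. The family $\mathcal F$ consists of the subsets of $H$ that

- lie in one component of $G_i$, and
- have diameter at most $2^{-(i-s)}$ in the metric $\rho_s$ of the level-$s$ ancestor of $H$, for every $s<i$.

Let $\mathcal H_{i+1}$ consist of all the resulting labeled parts, and set $\mu_{i+1}=4\mu_i'+\theta_{i+1}$.

**The hypothesis holds.** By induction,

$$\mu_i\ge\theta_i+\sum_{s<i}4^{i-s}(\mu_s'-\mu_s).$$

The partition into components of $G_i$ has boundary mass at most $\eta\theta_i$ at each vertex. For every $s<i$, refine it by the random partition that item 2 provides for the level-$s$ ancestor with $j=i-s$. Restricted to $H$, this is a random partition into members of $\mathcal F$ with expected boundary mass at most $\eta\mu_i$.

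We stop at the first level $I\ge1$ for which $G_{I-1}$ has no edges. Then $\mathcal H_I$ consists of singletons. Let $\mathcal T=\bigcup_i\mathcal H_i$. Induction, using item 3 with $X=H$, also gives

$$\mu_i\ge\partial\mathcal H_i,\qquad\mu_{i+1}\le52\mu_i',\qquad\mu_i(V)\le2n\theta_i .\tag{9}$$

**The congestion telescopes.** Fix $v$, and let $N_i=|\mathcal H_i(v)|$, with $N_i=1$ for $i\ge I$. The cluster of $v$ at level $i+j+1$ has $\rho_i$-diameter at most $2^{-j}$. So the $\rho_i$-ball of radius $2^{-j}$ around $v$ has at least $N_{i+j+1}$ vertices. It follows that

$$\sum_{i<I}\big(h_i(v)-1\big)\le\sum_{i<I}\Big(\ln\frac{N_i}{N_{i+1}}+\sum_{j\ge1}2^{-j}\ln\frac{N_i}{N_{i+j+1}}\Big)\le\Big(1+\sum_{j\ge1}\frac{j+1}{2^j}\Big)\ln n=4\ln n.\tag{10}$$

**Routing the masses.** Writing $\pi_H$ for the label of $H$ at its level, define

$$\mathcal M_i=\sum_{H\in\mathcal H_i}\langle\mu_i,\pi_H\rangle_H,\qquad\mathcal N_i=\sum_{H\in\mathcal H_i}\langle\mu_{i+1},\pi_H\rangle_H,\qquad\mathcal W_i=\sum_{H\in\mathcal H_i}W_H^{h_i}.$$

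Items 3 and 4, Lemma 1.2, (9), and the inequality $52\cdot144\eta\le1/2$ give

$$\mathcal M_{i+1}\le\tfrac12\mathcal M_i+O(\mathcal W_i),\qquad\mathcal N_i\le312\,\mathcal M_i+O(\mathcal W_i).\tag{11}$$

For polynomially bounded weights we have $I=O(\log n)$, and (10) already bounds $\sum_i\mathcal W_i$. For general weights, we show that each edge matters on only $O(\log n)$ levels.

Call $e=uv$ *heavy* at level $i$ if $c_e>n\theta_i$, and write $d(e)=d(u,v)$. Given $d$, let $d_i$ be the shortest-path metric of the complete graph on $V$ in which heavy edges have length $0$ and all other pairs have length $d$. Then $d_i\le d\le d_i+\sum_{e\text{ heavy}}d(e)$. The total mass in each of $\mathcal M_{i+1}$ and $\mathcal N_i$ is $O(n\theta_i)$, by (9). Applying (11) to $d_i$ therefore shows that (11) holds for $d$ with $\mathcal W_i$ replaced by

$$\mathcal W_i^*=n\theta_i\sum_{e\text{ heavy}}d(e)+\sum_{\substack{uv\text{ not heavy}\\ \mathcal H_i(u)=\mathcal H_i(v)}}\big(h_i(u)+h_i(v)\big)c_{uv}\,d(u,v).$$

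We claim that $\sum_i\mathcal W_i^*=O(\log n)W_V$. The heavy terms form a geometric series for each edge, and contribute $O(W_V)$. By (10), the terms $h_i-1$ contribute $O(\log n)W_V$. What remains is a term $2c_ed(e)$ for each level $i$ at which $e$ is inside a cluster and is not heavy. There are two cases.

- If $c_e/n\le\theta_i\le n^4c_e$, then $i$ is one of $O(\log n)$ levels.
- If $\theta_i>n^4c_e$, then $i\ge1$ and the endpoints of $e$ are connected in $G_{i-1}$. All such edges together contribute at most $2\theta_in^{-2}\sum_{e'\in E(G_{i-1})}d(e')$ at level $i$. An edge $e'$ appears in this sum only while $\theta_i\le48nc_{e'}/\eta$. So its coefficients sum to $O(c_{e'})$ over all levels.

This proves the claim. Since $G$ is connected, $\mathcal M_0\le n\theta_0\sum_ed(e)\le W_V$. We conclude that

$$\sum_{i\le I}\mathcal M_i+\sum_{i<I}\mathcal N_i=O(\log n)\,W_V.\tag{12}$$

**Routing a feasible demand.** Define one demand $D^*$ as follows. For each $i<I$ and each $C\in\mathcal H_{i+1}$ with parent $H\in\mathcal H_i$, send $\delta(C)$ units from $\pi_C$ to $\pi_H$, according to the product distribution. For each vertex $v$, send $\delta(\{v\})$ units from $v$ to the label of $\{v\}\in\mathcal H_I$.

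By (9) we have $\delta(C)\le\mu_{i+1}(C)$, so

$$\delta(C)\,d(\pi_C,\pi_H)\le\langle\mu_{i+1},\pi_C\rangle_C+\langle\mu_{i+1},\pi_H\rangle_C .$$

The terms for the vertices sum to at most $\mathcal M_I$. By (12) and Fact 1.1, $D^*$ can be routed with congestion $O(\log n)$. Fix such a routing, and normalize each of its constituent flows to value $1$.

To send one unit from $u$ to $v$, follow these flows from $u$ up through the labels of its ancestors, as far as the lowest cluster that contains both vertices, and then down to $v$. The flow of a cluster $C$ is used only by pairs that $C$ separates. A $\mathcal T$-feasible demand thus uses it with total value at most $\delta(C)$. Its congestion is therefore at most that of $D^*$. ∎

Finally, we read the decomposition off the tree.

*Proof of Corollary 2.3.* Process the sets $S\in\mathcal T\setminus\{V\}$ from the leaves upward. Let $S'$ be the set of vertices of $S$ that are still unassigned when $S$ is processed. If $\delta(S)<\epsilon\mu(S')/2$, then *select* $S$ and make $S'$ a part. The vertices left at the end, if any, form the last part.

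Every edge between two parts leaves some selected set, and the sets $S'$ of the selected sets are disjoint. So these edges weigh at most $\epsilon\mu(V)/2$ in total, which gives the first property.

Let $D$ be as in the second property. A selected set separates no pair within a part. If an unselected set $S$ separates such a pair, then the member of the pair in $S$ belongs to $S'$. So the demand across $S$ is at most $\mu(S')\le2\delta(S)/\epsilon$. Thus $\epsilon D/2$ is $\mathcal T$-feasible, and Theorem 2.2 completes the proof. ∎

Both results are tight, by the example of [LR99]. Take an unweighted $3$-regular graph of constant edge expansion, with $\mu\equiv1$ and $\epsilon$ a small constant. The first property forces one part to have more than $n/2$ vertices. Put demand $1/n$ on every pair in that part. The total demand is $\Omega(n)$, the average distance is $\Omega(\log n)$, and the total capacity is $O(n)$. So the congestion is $\Omega(\log n)$.
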